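# Kodaira Fibrations Without Étale Multisections

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $g\ge 3$ we construct a Kodaira fibration with fibres of genus $g$ which has no holomorphic section after any finite étale base change. Its Picard number remains $2$ under all such base changes. Nevertheless it is a deformation of a Kodaira fibration which has a holomorphic section. The construction rests on a Lefschetz theorem for multisections over very general complete intersection curves, valid for all finite étale covers of the curve at once.

**Contents**

§0. Introduction
§1. Slope estimates on generic complete intersection curves
§2. Extension of multisections with small ramification
§3. Étale multisections over the moduli space of curves
§4. Kodaira fibrations without étale multisections

## §0. Introduction

Let $B$ be a smooth, projective, and connected complex curve, $K$ its function field, and $K^{\mathrm{ur}}$ the maximal unramified extension of $K$. Let $f:X\to B$ be a *Kodaira fibration*: a smooth projective morphism whose fibres are connected curves of genus $g$, not all isomorphic. Then $g\ge 3$ (cf. [Kas]). If $F$ is a fibre, we have an exact sequence of topological fundamental groups
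$$1\to \pi_1(F)\to \pi_1(X)\to \pi_1(B)\to 1. \tag{0.1}$$

A *multisection* of $f$ is a finite morphism of curves $\pi:B'\to B$ together with a morphism $\sigma:B'\to X$ such that $f\circ\sigma=\pi$. It is *étale* if $\pi$ is étale. Multisections always exist, since $X$ is projective. Étale multisections give the $K^{\mathrm{ur}}$-points of the generic fibre, and each of them splits (0.1) over a subgroup of finite index.

**The Multisection Problem for Kodaira Fibrations.** Does every Kodaira fibration have an **étale** multisection? Does it have one, at least, when (0.1) splits?

The first question is the holomorphic form of a question of Mess about surface bundles over surfaces (cf. [Kirby], Problem 2.17). The answer is yes for the examples of Atiyah and Kodaira, and for the double étale fibrations of [Catanese-Rollenske] (cf. [Bregman], §4).

Negative results were known over the whole moduli space. Hubbard proved that the universal curve over Teichmüller space has no holomorphic section if $g\ge3$ (cf. [Hubbard]). Chen and Salter excluded continuous multisections over $\mathcal M_g$ for $g\ge 4$ (cf. [Chen-Salter]).

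Over a complete curve, Xu used a construction of Lee and Serván to obtain Kodaira fibrations for which (0.1) splits and $f$ has no holomorphic section (cf. [Xu]). That result concerns sections over $B$ itself. We know of no earlier example of a Kodaira fibration without étale multisections. We answer both questions in the negative, in every possible fibre genus (cf. Theorem 4.2).

**Theorem 1.** *For every $g\ge 3$ there is a Kodaira fibration $f:X\to B$ with fibres of genus $g$ which has the following properties.*

*(i) $f$ has **no étale multisection**. Equivalently, its generic fibre has no $K^{\mathrm{ur}}$-point.*

*(ii) Every $K^{\mathrm{ur}}$-point of the Jacobian of the generic fibre is **torsion**. For every connected finite étale cover $B'\to B$, the surface $X\times_BB'$ has **Picard number $2$**.*

*(iii) $f$ is a deformation of a Kodaira fibration which has a holomorphic section. In particular, $f$ has a $C^\infty$ section and (0.1) **splits**.*

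The main step is the following Lefschetz theorem (cf. Theorem 2.2.1, which also allows some ramification).

**Theorem 2.** *Let $S\subset\mathbb P^N$ be a normal projective variety of dimension $n\ge2$, and $U\subset S$ a smooth open subset whose complement has codimension at least $2$. Let $f:X\to U$ be either a non-isotrivial smooth projective family of curves of genus at least $2$, or a projective abelian scheme such that $R^1f_*\mathbb C$ has no non-zero unitary sub-local system. Let $B\subset U$ be a very general complete intersection of $n-1$ hypersurfaces of degree $d\gg0$. Then **every étale multisection of $f$ over $B$ is a restriction of an étale multisection of $f$ over $U$**.*

The extension of sections from a very general curve to the ambient variety was studied in [Graber-Harris-Mazur-Starr] and [Graber-Starr]. The difficulty in Theorem 2 is that $B$ has infinitely many étale covers which do not come from $U$, and one value of $d$ has to serve for all of them. For results on abelian unramified covers see [MW].

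In §1 we prove two estimates. The bundle of first order deformations of $B$ which fix a given point has minimal slope at least $-\varepsilon\deg B$. The vertical tangent bundle along a multisection has maximal slope at most $-c\deg B$ per sheet. Both estimates survive finite pull-back. In §2 we deduce that a multisection cannot move when $B$ is deformed with a point held fixed, so that it comes from $U$. This use of kernel bundles on the universal complete intersection goes back to [Ein] and [Voisin]. Semistability is used to treat all finite covers of a curve together, for a different problem, in [Landesman-Litt].

In §3 we describe the étale multisections of the universal curve and of the universal Jacobian. In §4 we prove Theorem 1.

**Notations.** Varieties are irreducible, and are complex unless otherwise stated. Curves are smooth, projective, and connected. We write $\Theta$ for tangent sheaves, and $R_\pi$ for the ramification divisor of a finite morphism of curves $\pi$.

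An étale multisection of a morphism $X\to U$, with $U$ smooth, is a connected finite étale cover $U'\to U$ together with a $U$-morphism $U'\to X$.

We write $\mu_{\min}(E)$ and $\mu_{\max}(E)$ for the extreme Harder–Narasimhan slopes of a sheaf $E$. Recall that $\operatorname{Hom}(E,E')=0$ if $\mu_{\min}(E)>\mu_{\max}(E')$.

The letter $k$ denotes a countable algebraically closed subfield of $\mathbb C$. A complex point of a $k$-variety is *$k$-generic* if it lies on no proper closed $k$-subvariety. A very general point is $k$-generic.

## §1. Slope estimates on generic complete intersection curves

### 1.1. Generic curves

Let $S\subset\mathbb P^N$ be a normal projective variety of dimension $n\ge 2$, and $H=\mathcal O_S(1)$. Let $U\subset S$ be a smooth open subset whose complement has codimension at least $2$. Assume that $S$ and $U$ are defined over $k$.

Write $V_d\subset H^0(S,\mathcal O_S(d))$ for the image of the forms of degree $d$. Let $P_d\subset V_d^{\,n-1}$ be the open set of tuples whose zero scheme in $S$ is a smooth connected curve contained in $U$. It is non-empty by Bertini's theorem. A *generic curve of type $d$* is the curve $B$ defined by a $k$-generic point of $P_d$. Its degree is $\deg B=d^{n-1}H^n$.

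We use the following three facts about slope semistability in characteristic zero.

(a) The pull-back of a semistable torsion-free sheaf by a finite surjective morphism of normal projective varieties is semistable modulo torsion, for the pulled-back polarisation (cf. [Huybrechts-Lehn], Lemma 3.2.2). In particular, $\mu_{\min}(\pi^*E)=\deg\pi\cdot\mu_{\min}(E)$ for a finite morphism of curves $\pi$.

(b) For $e\ge1$, the kernel $K_e$ of the evaluation map $H^0(\mathbb P^n,\mathcal O(e))\otimes\mathcal O\to\mathcal O(e)$ is semistable on $\mathbb P^n$ (cf. [Flenner], Corollary 2.2).

(c) Let $E$ be a semistable torsion-free sheaf on $S$. For all $d\gg 0$, the restriction of $E$ to the curve defined by a general point of $P_d$ is semistable (cf. [Flenner], Theorem 1.2).

Semistability is an open condition. So if $E$ is defined over $k$, then (c) applies to every generic curve of type $d\gg0$.

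### 1.2. The kernel bundle

Write
$$M_d=\operatorname{Ker}\big(V_d\otimes\mathcal O_S\to\mathcal O_S(d)\big).$$
Its fibre at $x\in S$ consists of the elements of $V_d$ which vanish at $x$.

**Proposition 1.2.1.** *Let $\varepsilon>0$. For all $d\gg0$ and every generic curve $B$ of type $d$,*
$$\mu_{\min}(M_d|_B)\ge-\varepsilon\deg B.$$

*Proof.* The bundle $K_e$ has rank $\binom{n+e}{n}-1$ and degree $-e$. As $n\ge2$, we may fix $e$ so large that its slope is at least $-\varepsilon$.

Fix a linear form $\ell_0$ over $k$ which is not identically zero on $S$. Choose subspaces $L_1,\dots,L_m$ of $H^0(\mathbb P^N,\mathcal O(1))$, defined over $k$ and of dimension $n+1$, such that each $L_j$ contains $\ell_0$ and has no common zero on $S$, and such that the $L_j$ together span all linear forms. This is possible because $\ell_0$ and $n$ general linear forms have no common zero on $S$.

Each $L_j$ defines a finite morphism $\rho_j:S\to\mathbb P^n$. The graded ring $\bigoplus_d V_d$ is finite over $\operatorname{Sym}L_j$. Hence, for $d\gg0$,
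$$V_{d-1}=\operatorname{Sym}^{e-1}L_j\cdot V_{d-e}\qquad(1\le j\le m). \tag{1.1}$$
Multiplication of forms gives a morphism
$$\bigoplus_{j=1}^m\rho_j^*K_e\otimes V_{d-e}\longrightarrow M_d. \tag{1.2}$$

We claim that (1.2) is surjective at each point $x$ with $\ell_0(x)\ne0$. The fibre of $M_d$ at $x$ is spanned by the products $\ell G$, where $\ell$ is a linear form vanishing at $x$ and $G\in V_{d-1}$. Since each $L_j$ contains $\ell_0$, the linear forms vanishing at $x$ are spanned by those which lie in some $L_j$. For such a form $\ell\in L_j$, the space $\ell\cdot\operatorname{Sym}^{e-1}L_j$ lies in the fibre of $\rho_j^*K_e$ at $x$. The claim now follows from (1.1).

By (a), (b), and (c), for $d\gg0$ the source of (1.2) restricts to a semistable bundle on $B$, of slope at least $-\varepsilon\deg B$. The generic curve $B$ is not contained in $\{\ell_0=0\}$. So this semistable bundle maps non-trivially to every non-zero quotient bundle of $M_d|_B$. Applying this to the semistable quotient of smallest slope proves the proposition. ∎

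### 1.3. The vertical cotangent bundle along a multisection

**Definition 1.3.1.** A smooth projective morphism $f:X\to U$ is **positive** if it is of one of the following two types.

(C) Its fibres are connected curves of genus $g\ge2$, not all isomorphic.

(A) It is an abelian scheme of positive relative dimension, and $R^1f_*\mathbb C$ has no non-zero sub-local system with unitary monodromy.

**Proposition 1.3.2.** *Let $f$ be positive and defined over $k$. There is a constant $c>0$ such that the following holds for all $d\gg0$ and every generic curve $B$ of type $d$. For every finite morphism of curves $\pi:B'\to B$ and every $U$-morphism $\sigma:B'\to X$,*
$$\mu_{\min}(\sigma^*\Omega_{X/U})\ge c\cdot\deg\pi\cdot\deg B .$$

*Proof.* *Type (C).* Let $\lambda=\det f_*\omega_{X/U}$, extended to a Weil divisor class on $S$. Then $\deg\lambda|_B=d^{n-1}(\lambda\cdot H^{n-1})$.

The curve $B$ passes through a pair of points which is $k$-generic in $U\times U$, so the family over $B$ is not isotrivial. The class $\lambda$ is the pull-back of an ample class under the period map. By Torelli's theorem $\deg\lambda|_B>0$, and hence $\lambda\cdot H^{n-1}>0$.

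Consider the surface $X'=X\times_UB'$. Let $\omega$ be its relative canonical class over $B'$, and $Z\subset X'$ the section defined by $\sigma$. The class $\omega-(2g-2)Z$ has degree zero on the fibres, so its square is at most $0$ by the Hodge index theorem. Adjunction gives $Z^2=-\omega\cdot Z$. Therefore
$$\omega^2\le 4g(g-1)\,\omega\cdot Z .$$
All fibres are smooth, so Noether's formula gives $\omega^2=12\deg\pi\cdot\deg\lambda|_B$. Since $\omega\cdot Z=\deg\sigma^*\Omega_{X/U}$, we may take
$$c=\frac{3\,(\lambda\cdot H^{n-1})}{g(g-1)\,H^n}.$$

*Type (A).* Let $E=f_*\Omega_{X/U}$, extended to a reflexive sheaf on $S$. Then $\sigma^*\Omega_{X/U}=\pi^*(E|_B)$. Apply (c) to the graded pieces of the Harder–Narasimhan filtration of $E$. For $d\gg0$ we obtain
$$\mu_{\min}(E|_B)=d^{n-1}\mu_{\min}(E).$$
By (a), it suffices to prove that $\mu_{\min}(E|_B)>0$ for one such curve. We may then take $c=\mu_{\min}(E)/H^n$.

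For general $B$ the map $\pi_1(B)\to\pi_1(U)$ is surjective (cf. [Goresky-MacPherson], Part II, 1.2). So $R^1f_*\mathbb C|_B$ has no non-zero unitary sub-local system. The associated Higgs bundle is $(E\oplus R^1f_*\mathcal O_X)|_B$. Its Higgs field maps the first summand into the second, twisted by $\Omega_B$, and kills the second. This Higgs bundle is polystable of degree zero (cf. [Simpson], Corollary 1.3 and §4).

Suppose that $Q$ is a non-zero quotient bundle of $E|_B$ with $\deg Q\le0$. Then $Q$, with the zero Higgs field, is a quotient Higgs bundle. By polystability it has degree zero and is a direct summand. It therefore corresponds to a non-zero unitary direct summand of $R^1f_*\mathbb C|_B$, a contradiction. ∎

## §2. Extension of multisections with small ramification

### 2.1. A rigidity criterion

In this subsection $U$ is any smooth $k$-variety, and $f:X\to U$ is a smooth projective $k$-morphism with connected fibres.

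Let $P$ be a smooth $k$-variety, and $\mathcal B\to P$ a smooth projective family of connected curves. Let $q:\mathcal B\to U$ be a dominant $k$-morphism which is non-constant on the fibres of $\mathcal B\to P$. Fix a $k$-generic point $t\in P(\mathbb C)$, and write $B=\mathcal B_t$ and
$$M=\operatorname{Ker}\big(dq:\Theta_{\mathcal B}|_B\to q^*\Theta_U|_B\big).$$
Put $m=\max\{0,-\mu_{\min}(M)\}$, with $m=0$ if $M=0$.

**Proposition 2.1.1.** *Let $\pi:B'\to B$ be a finite morphism of curves, and $\sigma:B'\to X$ a morphism with $f\sigma=q\pi$. Assume that*
$$\mu_{\min}(\sigma^*\Omega_{X/U})>\deg R_\pi+m\deg\pi. \tag{2.1}$$
*Then there is a closed **$k$-subvariety** $W\subset X$, **generically finite** and dominant over $U$, which contains $\sigma(B')$. Moreover, $\sigma(B')$ contains a $k$-generic point of $W$.*

*Proof.* The data $(B',\pi,\sigma)$ are defined over a finitely generated extension of $k(t)$ inside $\mathbb C$. By spreading out we obtain:

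- a smooth morphism of $k$-varieties $P'\to P$, and a $k$-generic point $t'$ of $P'$ above $t$;
- a smooth projective family of connected curves $\mathcal B'\to P'$;
- a finite $P'$-morphism $\mathcal B'\to\mathcal C=\mathcal B\times_PP'$ and a $U$-morphism $\mathcal B'\to X$, whose fibres at $t'$ are $\pi$ and $\sigma$.

We denote the last two morphisms again by $\pi$ and $\sigma$, and the composite $\mathcal C\to\mathcal B\to U$ again by $q$. Let $W$ be the closure of $\sigma(\mathcal B')$. It dominates $U$.

Write $\widetilde M=\operatorname{Ker}(dq:\Theta_{\mathcal C}|_B\to q^*\Theta_U|_B)$. The map $\Theta_{\mathcal C}|_B\to\Theta_{\mathcal B}|_B$ is surjective, and its kernel is a trivial bundle. So $\widetilde M$ is an extension of $M$ by a trivial bundle, and all its Harder–Narasimhan slopes are at least $-m$.

Consider
$$d\pi:\Theta_{\mathcal B'}|_{B'}\longrightarrow\pi^*(\Theta_{\mathcal C}|_B).$$
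Both bundles have $\Theta_{P',t'}\otimes\mathcal O_{B'}$ as a quotient, and $d\pi$ induces the identity on it. On the kernels, $d\pi$ induces the inclusion $\Theta_{B'}\subset\pi^*\Theta_B=\Theta_{B'}(R_\pi)$. Hence $d\pi$ is injective, and its image contains $\pi^*(\Theta_{\mathcal C}|_B)(-R_\pi)$. We may therefore define
$$\varphi=d\sigma\circ(d\pi)^{-1}:\ \pi^*\widetilde M(-R_\pi)\longrightarrow\sigma^*\Theta_X .$$
Since $f\sigma=q\pi$, we have $df\circ\varphi=0$. So $\varphi$ takes values in $\sigma^*\Theta_{X/U}$.

By 1.1(a), all slopes of the source of $\varphi$ are at least $-m\deg\pi-\deg R_\pi$. By (2.1) this number exceeds $\mu_{\max}(\sigma^*\Theta_{X/U})$. Thus $\varphi=0$.

Consequently, at all but finitely many points $z\in B'$, the kernel of $d(q\pi)_z$ on the tangent space of $\mathcal B'$ is contained in the kernel of $d\sigma_z$. The reverse inclusion follows from $f\sigma=q\pi$. So the two differentials have the same rank at $z$.

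As $t'$ is $k$-generic, all but countably many points of $B'$ are $k$-generic in $\mathcal B'$. At such a point the two ranks are $\dim U$ and $\dim W$, by generic smoothness. Hence $\dim W=\dim U$. Finally, $\sigma$ maps such a point to a $k$-generic point of $W$. ∎

### 2.2. Complete intersection curves

We return to the notations of §1. The following statement contains Theorem 2.

**Theorem 2.2.1.** *Let $f:X\to U$ be positive and defined over $k$. There are $\delta>0$ and $d_0$ with the following property. Let $B$ be a generic curve of type $d\ge d_0$. Let $\pi:B'\to B$ be a finite morphism of curves with*
$$\deg R_\pi\le\delta\cdot\deg\pi\cdot\deg B,$$
*and let $\sigma:B'\to X$ be a $U$-morphism.*

*(i) There are a normal variety $S'$, a finite surjective morphism $S'\to S$, an $S$-morphism $\iota:B'\to S'$, and a rational map $\sigma':S'\dashrightarrow X$ over $S$, such that $\sigma'$ is defined at the generic point of $\iota(B')$ and $\sigma=\sigma'\circ\iota$.*

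*(ii) If $\pi$ is **étale**, these can be chosen so that $U'=S'\times_SU$ is **étale** over $U$ and $\sigma'$ is a morphism on $U'$.*

*Proof.* Let $c$ be the constant of Proposition 1.3.2, and put $\delta=\varepsilon=c/3$. Choose $d_0$ so that Propositions 1.2.1 and 1.3.2 apply for $d\ge d_0$.

We use 2.1 for the universal curve
$$\mathcal B=\{(F_1,\dots,F_{n-1},x)\in P_d\times U:\ F_1(x)=\dots=F_{n-1}(x)=0\}.$$
A vector $(G_1,\dots,G_{n-1},v)$ is tangent to $\mathcal B$ if and only if $G_i(x)+dF_i(v)=0$ for all $i$. It is killed by $dq$ if and only if $v=0$. Hence $M=(M_d|_B)^{\oplus(n-1)}$, and $m\le\varepsilon\deg B$.

Since $\delta+\varepsilon<c$, the inequality (2.1) holds. Let $W$ be the $k$-variety given by Proposition 2.1.1.

(i) Let $S'$ be the normalisation of $S$ in the function field of $W$, and $\sigma':S'\dashrightarrow W$ the natural birational map. Both are defined over $k$. The curve $\sigma(B')$ contains a $k$-generic point of $W$, so it meets an open set over which $\sigma'$ is an isomorphism. The rational map $\sigma'^{-1}\circ\sigma$ extends to the required morphism $\iota$.

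(ii) The scheme $B_1=B\times_SS'$ is cut out on $S'$ by $n-1$ $k$-generic members of an ample linear system without base points. The variety $S'$ is normal and defined over $k$. By Bertini's theorem, $B_1$ is a smooth connected curve.

The morphism $\pi$ factors as $B'\to B_1\to B$. As $\pi$ is étale, so is $B_1\to B$. Thus $S'\to S$ is unramified at every point above $B$. Its branch locus is then a closed subset of $S$ disjoint from $B$. Since $B$ meets every divisor of $S$, the branch locus has codimension at least $2$. By the Zariski–Nagata purity theorem, $U'\to U$ is étale. In particular $U'$ is smooth.

Let $\Gamma\subset X\times_UU'$ be the closure of the graph of $\sigma'$. The morphism $\Gamma\to U'$ is projective and birational. If it were not an isomorphism, one of its fibres would contain a rational curve, by a theorem of Abhyankar (cf. [Debarre], Proposition 1.43). But the fibres of $f$ contain no rational curve. So $\sigma'$ is a morphism on $U'$. ∎

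### 2.3. Covers with generic branch points

Let $q_*:B_*\to B_0$ be a finite morphism of curves of degree $a$, branched at $b$ points. The stack of covers of $B_0$ with the same ramification type, and with ordered branch points, is étale over the configuration space of $b$ distinct points of $B_0$ (cf. [Bertin-Romagny]).

Choose a connected étale chart $P$ of this stack containing a point $t_*$ which represents $q_*$. We obtain a smooth projective family of curves $\mathcal B\to P$ and a morphism $q:\mathcal B\to B_0$ which restricts to $q_*$ at $t_*$. The branch points $x_1(t),\dots,x_b(t)$ of $\mathcal B_t\to B_0$ give local coordinates on $P$. Near a point above $x_i$ with ramification index $e$, the morphism $q$ has the form
$$(z,x_1,\dots,x_b)\longmapsto x_i+z^e. \tag{2.2}$$

**Proposition 2.3.1.** *Let $f_0:X_0\to B_0$ be a smooth projective morphism with connected fibres. Assume that every multisection $(\pi,\sigma)$ of $f_0$ satisfies*
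$$\mu_{\min}(\sigma^*\Omega_{X_0/B_0})\ge\deg\pi. \tag{2.3}$$
*Assume that $f_0$, $P$, $\mathcal B$, and $q$ are defined over $k$, and let $t\in P(\mathbb C)$ be $k$-generic. Let $\pi:B'\to\mathcal B_t$ be a connected finite **étale** cover, and $\sigma:B'\to X_0$ a $B_0$-morphism. Then $\sigma$ factors, over $B_0$, through an **étale multisection of $f_0$**.*

*Proof.* Write $B=\mathcal B_t$, and let $R_i$ be the part of the ramification divisor of $B\to B_0$ above $x_i(t)$. Then $\deg R_i\le a-1$.

The sheaf $M$ of 2.1 injects into $\Theta_{P,t}\otimes\mathcal O_B=\bigoplus_i\mathcal O_B\,\partial/\partial x_i$. In the coordinates (2.2), the vector field $\alpha\,\partial/\partial z+\sum_j\beta_j\,\partial/\partial x_j$ is killed by $dq$ if and only if $e\alpha z^{e-1}+\beta_i=0$. It follows that
$$M\simeq\bigoplus_i\mathcal O_B(-R_i),$$
and so $m\le a-1$.

The cover $B'\to B_0$ has degree $a\deg\pi$. By (2.3),
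$$\mu_{\min}(\sigma^*\Omega_{X_0/B_0})\ge a\deg\pi>m\deg\pi.$$
As $R_\pi=0$, Proposition 2.1.1 applies. Thus $\sigma$ factors through the normalisation $\widetilde W$ of a one-dimensional $k$-subvariety $W\subset X_0$.

The branch points of $\widetilde W\to B_0$ lie in $B_0(k)$. They are also branch points of $B'\to B_0$, hence lie among the $x_i(t)$. But no $x_i(t)$ lies in $B_0(k)$, because $t$ is $k$-generic. So $\widetilde W\to B_0$ is étale. ∎

## §3. Étale multisections over the moduli space of curves

Let $g\ge3$. Let $\mathcal M$ be the moduli space of curves of genus $g$ with a symplectic level $3$ structure. It is a smooth quasi-projective variety. Write $\mathcal X\to\mathcal M$ for the universal curve and $\mathcal J\to\mathcal M$ for its Jacobian.

### 3.1. The universal curve

**Proposition 3.1.1.** *The morphism $\mathcal X\to\mathcal M$ has no étale multisection.*

*Proof.* Teichmüller space is the universal cover of $\mathcal M$. An étale multisection would pull back to a holomorphic section of the universal curve over Teichmüller space. For $g\ge3$ there is no such section, by the main theorem of [Hubbard]. ∎

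### 3.2. The universal Jacobian

The next proposition is needed only for part (ii) of Theorem 1. For covers defined by subgroups of $\operatorname{Sp}_{2g}(\mathbb Z)$ it is due to Hain (cf. [Hain]). We need arbitrary finite étale covers, and give a proof.

The proof uses Teichmüller curves. Sections of Jacobians over such curves were studied in [Möller], and a density argument for sections of the universal curve appears in [Apisa]. The input we need is the following theorem of Shioda (cf. [Shioda], Theorem 5.1): if $Y$ is a connected finite étale cover of the open modular curve $Y(3)$, then every section of the universal elliptic curve over $Y$ is torsion.

**Proposition 3.2.1.** *Let $\mathcal M'\to\mathcal M$ be a connected finite étale cover. Every section $\nu$ of $\mathcal J$ over $\mathcal M'$ is **torsion**.*

Locally on $\mathcal M'$ we identify the homology groups of the fibres $C_x$ of $\mathcal X$. We may then write $\nu=u \bmod H_1(C_x,\mathbb Z)$, where $u$ is a real analytic function with values in $H_1(C_x,\mathbb R)$. For a tangent vector $v$ at $x$ and a form $\omega\in H^0(C_x,\Omega)$, put
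$$\beta(v,\omega)=\int_{du(v)}\omega .$$

Let $\omega_x$ be a local holomorphic section of the Hodge bundle. The function $\int_{u(x)}\omega_x$ is holomorphic, because $\nu$ is holomorphic. The class $[\omega_x]\in H^1(C_x,\mathbb C)$ is also a holomorphic function of $x$. By the Leibniz rule, $\beta$ is complex linear in $v$.

Write $C=C_x$. The cotangent space of $\mathcal M'$ at $x$ is $H^0(C,\Omega^{\otimes2})$. So there is a linear map $A:H^0(C,\Omega)\to H^0(C,\Omega^{\otimes2})$ such that
$$\beta(\mu,\omega)=\int_CA(\omega)\,\mu \tag{3.1}$$
for every Beltrami differential $\mu$ on $C$.

**Lemma 3.2.2.** *If $\omega$ has simple zeros, then $\beta(\bar\omega/\omega,\omega)=0$.*

*Proof.* The pairs $(x,\omega)$, where $\omega$ has simple zeros, form a manifold. The periods of $\omega$ relative to its zeros are local coordinates on it (cf. [Zorich]). The path $s\mapsto\omega+s\bar\omega$ is linear in these coordinates, and its image in $\mathcal M'$ has tangent vector $\bar\omega/\omega$ at $s=0$. Hence $\beta(\bar\omega/\omega,\omega)$ is a continuous function of $(x,\omega)$.

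By density we may assume that all relative periods lie in $\mathbb Q(i)$. After multiplying $\omega$ by a positive integer, they lie in $\mathbb Z[i]$. Integration then gives a cover $p:C\to E=\mathbb C/\mathbb Z[i]$, branched only above $0$, with $\omega=p^*dz$.

Let $\mathcal E\to Y(3)$ be the universal elliptic curve, and regard $E$ as one of its fibres. The group $\pi_1(Y(3))$ is free, so
$$\pi_1(\mathcal E\setminus0)=\pi_1(E\setminus0)\rtimes\pi_1(Y(3)).$$
A subgroup of finite index of the second factor normalises the subgroup of $\pi_1(E\setminus 0)$ which defines $p$. Therefore, over some connected finite étale cover $Y\to Y(3)$, the cover $p$ extends to a finite morphism $p:\mathcal C_Y\to\mathcal E_Y$ of smooth families of curves, étale away from the zero section.

After a further finite étale cover of $Y$, the family $\mathcal C_Y$ is induced by a morphism $Y\to\mathcal M'$ which sends the base point to $x$. Near the base point, the complex structures on the fibres of $\mathcal E_Y$ are defined by the forms $dz+s\,d\bar z$. So $\bar\omega/\omega$ is the image of a tangent vector $v$ of $Y$.

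The norm $p_*\nu$ is a section of $\mathcal E_Y$, hence is torsion by Shioda's theorem. Thus $p_*u$ is locally constant on $Y$, and
$$\beta(\bar\omega/\omega,\omega)=\int_{p_*du(v)}dz=0.\qquad\text{∎}$$

**Lemma 3.2.3.** *If $C$ is not hyperelliptic, then $A=0$.*

*Proof.* Fix a form $\omega_0$ with simple zeros. Cut $C$ along a canonical system of loops $a_j,b_j$ which avoids these zeros, and choose a point $z_0$ in the resulting polygon. Let $D\subset H^0(C,\Omega)$ be a small ball around $\omega_0$.

For $\omega\in D$, the zeros $z_1(\omega),\dots,z_{2g-2}(\omega)$ are simple, lie in the polygon, and vary holomorphically. Put
$$\phi_\omega=\frac{A(\omega)}{\omega},\qquad r_l(\omega)=\operatorname{Res}_{z_l(\omega)}\phi_\omega,\qquad w_l(\omega)=\int_{z_0}^{z_l(\omega)}\omega .$$
The $1$-form $\phi_\omega$ has at most simple poles. The functions $r_l$ and $w_l$ are holomorphic on $D$.

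For $\eta\in H^0(C,\Omega)$, Stokes' theorem on the polygon gives
$$\int_C\bar\eta\wedge\phi_\omega=L(\omega,\eta)-2\pi i\sum_l r_l(\omega)\,\overline{\int_{z_0}^{z_l(\omega)}\eta}\ , \tag{3.2}$$
where
$$L(\omega,\eta)=\sum_j\Big(\int_{a_j}\bar\eta\int_{b_j}\phi_\omega-\int_{b_j}\bar\eta\int_{a_j}\phi_\omega\Big).$$

By (3.1) and Lemma 3.2.2, the left side of (3.2) vanishes for $\eta=\omega$. So the function
$$G(\omega,\eta)=L(\omega,\eta)-2\pi i\sum_l r_l(\omega)\,\overline{w_l(\eta)}$$
vanishes on the diagonal of $D\times D$. It is holomorphic in $\omega$ and antiholomorphic in $\eta$. Hence it vanishes identically.

Fix $\omega\in D$. As $L$ is antilinear in $\eta$, the function $\eta\mapsto\sum_l\overline{r_l(\omega)}\,w_l(\eta)$ is the restriction to $D$ of a linear function. Its second derivatives therefore vanish. Since $\eta$ vanishes at $z_l(\eta)$, the derivatives of $w_l$ in directions $\theta,\theta'\in H^0(C,\Omega)$ are
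$$\partial_\theta w_l(\eta)=\int_{z_0}^{z_l(\eta)}\theta,\qquad\partial_{\theta'}\partial_\theta w_l(\eta)=-\operatorname{Res}_{z_l(\eta)}\frac{\theta\theta'}{\eta}.$$
By Max Noether's theorem, the products $\theta\theta'$ span $H^0(C,\Omega^{\otimes2})$. We conclude that
$$\sum_l\overline{r_l(\omega)}\,\operatorname{Res}_{z_l(\eta)}\frac{Q}{\eta}=0\qquad\text{for all }Q\in H^0(C,\Omega^{\otimes2}). \tag{3.3}$$

The map $Q\mapsto(\operatorname{Res}_{z_l(\eta)}Q/\eta)_l$ has kernel $\eta\cdot H^0(C,\Omega)$, so it has rank $2g-3$. By the residue theorem, its image is the hyperplane of $\mathbb C^{2g-2}$ on which the coordinates sum to zero. Hence (3.3) says that all the $r_l(\omega)$ are equal. Their sum is zero, so they all vanish, and $\phi_\omega$ is holomorphic.

Now $G=0$ gives $L(\omega,\eta)=0$ for $\eta\in D$, and hence for all $\eta$. Taking $\eta=\phi_\omega$ in (3.2), we find $\phi_\omega=0$. Thus $A$ vanishes on $D$, and so $A=0$. ∎

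*Proof of Proposition 3.2.1.* A real homology class on which all holomorphic forms vanish is zero. By Lemma 3.2.3, $du=0$ at every non-hyperelliptic point of $\mathcal M'$. These points are dense, so $u$ is locally constant.

The class of $u$ in $H_1(C,\mathbb R)/H_1(C,\mathbb Z)$ is therefore fixed by the monodromy group of $\mathcal M'$, which has finite index in $\operatorname{Sp}_{2g}(\mathbb Z)$. For some $r\ge1$ this group contains the transvections $y\mapsto y+r\langle y,\gamma\rangle\gamma$, where $\gamma$ runs through a basis of $H_1(C,\mathbb Z)$. Hence $r\langle u,\gamma\rangle\in\mathbb Z$ for all these $\gamma$, and $r\nu=0$. ∎

## §4. Kodaira fibrations without étale multisections

We keep the notations of §3. Let $\mathcal M_g^{*}$ be the Satake compactification of the coarse moduli space of curves. It is the closure of the Jacobian locus in the Satake compactification of $\mathcal A_g$. Its boundary consists of products of Jacobians of curves of smaller genus, and has codimension at least $2$ because $g\ge3$ (cf. [Harris-Morrison], 2.C).

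Let $S$ be the normalisation of $\mathcal M_g^*$ in the function field of $\mathcal M$. Then $U=\mathcal M$ is a smooth open subset of $S$, and its complement has codimension at least $2$. Fix a projective embedding of $S$, and a field $k$ over which $S$, $U$, $\mathcal X$, and $\mathcal J$ are defined.

The family $\mathcal X\to U$ is positive of type (C). The monodromy of $\mathcal J\to U$ has finite index in $\operatorname{Sp}_{2g}(\mathbb Z)$, so it is irreducible and not unitary. Thus $\mathcal J\to U$ is positive of type (A).

**Theorem 4.1.** *Let $B_0\subset\mathcal M$ be a generic curve of type $d\gg0$. Write $f_0:X_0\to B_0$ and $J_0\to B_0$ for the restrictions of $\mathcal X$ and $\mathcal J$. Then $f_0$ is a Kodaira fibration with **no étale multisection**, and every étale multisection of $J_0$ is **torsion**. Moreover, both $X_0$ and $J_0$ satisfy (2.3).*

*Proof.* The morphism $\mathcal M\to\mathcal M_g$ is finite, so $f_0$ is not isotrivial.

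By Theorem 2.2.1(ii), every étale multisection of $X_0$ or $J_0$ is a restriction of an étale multisection of $\mathcal X$ or $\mathcal J$ respectively. The first two assertions follow from Propositions 3.1.1 and 3.2.1.

The last assertion follows from Proposition 1.3.2, once $d$ is so large that $c\deg B_0\ge1$ for both families. ∎

It remains to arrange that the fibration deforms to one with a section. Let $B_*\subset X_0$ be a general hyperplane section, and $q_*:B_*\to B_0$ its projection. Let $\mathcal B\to P$ be the family of covers attached to $q_*$ in 2.3. For $t\in P(\mathbb C)$ write
$$f_t:X_t=X_0\times_{B_0}\mathcal B_t\longrightarrow\mathcal B_t .$$
These morphisms form a family of Kodaira fibrations with fibres of genus $g$, parametrised by the smooth connected variety $P$.

**Theorem 4.2.** *For very general $t\in P(\mathbb C)$, the Kodaira fibration $f_t$ has properties (i), (ii), and (iii) of Theorem 1.*

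*Proof.* Enlarge $k$ to a countable algebraically closed field over which $X_0$, $J_0$, and the family of covers are defined. Let $t$ be generic with respect to this field. By Theorem 4.1, Proposition 2.3.1 applies to both $X_0$ and $J_0$.

(i) An étale multisection of $f_t$ would factor through an étale multisection of $f_0$, and there is none. By properness, a point of the generic fibre over a finite unramified extension extends to an étale multisection. So there is no such point.

(ii) In the same way, every étale multisection of the Jacobian of $f_t$ factors through an étale multisection of $J_0$, and so is torsion.

Let $B'\to\mathcal B_t$ be a connected finite étale cover, and $X'=X_t\times_{\mathcal B_t}B'$. Let $\mathcal L$ be a line bundle on $X'$, of degree $l$ on the fibres. The bundle $\mathcal L^{\otimes(2g-2)}\otimes\omega_{X'/B'}^{\otimes(-l)}$ defines a section of the Jacobian over $B'$, which is torsion. So a positive power of this bundle is trivial on every fibre, and is therefore pulled back from $B'$.

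Thus $\operatorname{NS}(X')\otimes\mathbb Q$ is spanned by $\omega_{X'/B'}$ and the class of a fibre. These two classes are independent, since the fibre has square zero and has intersection number $2g-2$ with $\omega_{X'/B'}$.

(iii) The inclusion $B_*\subset X_0$ defines a holomorphic section of $f_{t_*}$. The morphisms $X_0\times_{B_0}\mathcal B\to\mathcal B$ and $\mathcal B\to P$ are proper submersions, and $P(\mathbb C)$ is connected. By Ehresmann's theorem, $f_t$ and $f_{t_*}$ are isomorphic as $C^\infty$ fibre bundles. So $f_t$ has a $C^\infty$ section, which splits (0.1). ∎

**Remarks 4.3.**

1) By (iii), no topological invariant of the surface bundle accounts for (i). In particular, Theorem 1 does not bear on Mess's question for continuous multisections.

2) Our examples depend on very general parameters. The method does not produce a Kodaira fibration without étale multisections which is defined over $\overline{\mathbb Q}$.
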